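\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\supp}{supp}
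\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Slow mixing of the 3D Ising model above a floor]{Exponentially slow mixing of the 3D Ising model\\ above a floor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Glauber dynamics for the Ising model in a cube of side $n$ in $\Z^3$ at low temperature $1/\beta$, with plus boundary conditions on the bottom face (a hard floor) and minus boundary conditions on the other five. At equilibrium, entropic repulsion lifts the interface between the two phases to a height of order $\log n$. For the SOS approximation of this interface, Caputo et al.\ showed that the same effect makes the dynamics exponentially slow.

We prove this for the Ising model itself: its mixing time is $e^{\Theta(n)}$. Started from all minus, the interface climbs through a sequence of metastable layers, and the time it needs to pass layer $k$ is $\exp(\Theta(R_k))$ for a scale $R_k=e^{(4\beta+O(1))k}$. In the half-space, the wetting layer at time $t$ has thickness $(1+O(1/\beta))\frac1{4\beta}\log\log t$.
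\end{abstract}

\maketitle

\section{Introduction}

Let $\pi_n$ be the Ising distribution on the cube $\Lambda_n=\{1,\dots,n\}^3$ above a \emph{hard floor}. The spins outside $\Lambda_n$ are fixed to plus at heights $z\le 0$ and to minus at heights $z\geq1$. A configuration $\sigma$ has probability proportional to $\exp(-\beta\cH(\sigma))$, where $\cH$ is the number of adjacent pairs of opposite spins, and $\beta$ is a large constant.

These boundary conditions force an interface between a plus phase on the floor and a minus phase above it. Without a floor, such an interface is rigid~\cite{Dob}. The floor obstructs its downward fluctuations, and to make room for them the interface rises to a height of order $\log n$~\cite{GL,CGL}. This is \emph{entropic repulsion}.

We ask how long the rise takes. In the \emph{Glauber dynamics} $(\sigma_t)$, each site is resampled at rate one from its conditional law given all the other spins. The mixing time $\tmix$ is the first time at which the total variation distance to $\pi_n$ is at most $1/4$ from every initial state. Our main result determines the order of $\log\tmix$.

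\begin{theorem}\label{thm:main}
There exist $\beta_0,C>0$ such that, for every $\beta>\beta_0$, there is $c_\beta>0$ for which the Glauber dynamics for $\pi_n$ satisfies, for all large $n$,
\[ e^{c_\beta n}\le \tmix\le e^{C\beta n}\,. \]
\end{theorem}

The slowdown arises because every layer is metastable. Let $\cP(\sigma)$, the \emph{wetting layer}, be the set of sites joined to the floor by a path of plus spins in $\Lambda_n$, and let $V_k(\sigma)$ be the number of its sites above height $k$. The next theorem gives the order of the logarithm of the time needed to pass layer $k$.

\begin{theorem}\label{thm:cascade}
There exist $\beta_0,c,C>0$ such that for every $\beta>\beta_0$ there are integers $R_k$ for which the following holds for all large $k$. One has $e^{(4\beta-C)k}\le R_k\le e^{(4\beta+C)k}$. If $C\beta R_k\le n\le e^{cR_k}$, then the dynamics in $\Lambda_n$ started from all minus satisfies
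\begin{align}
\E V_k(\sigma_t)&\le e^{-\beta}n^2 &&\text{for } t\le \exp(cR_k)\,,\label{eq:early}\\
\E V_k(\sigma_t)&\ge \beta^{-2}n^2 &&\text{for } t\ge \exp(C\beta^2R_k)\,.\label{eq:late}
\end{align}
\end{theorem}

In infinite volume the layer grows forever, at a doubly logarithmic rate. Let $m^*$ be the spontaneous magnetization of the model on $\Z^3$.

\begin{theorem}\label{thm:growth}
There exist $\beta_0,C>0$ such that the following holds for $\beta>\beta_0$. Run the dynamics on $\Z^2\times\{1,2,\dots\}$ above a plus floor, started from all minus, and let $m_t(z)$ be the expected spin at height $z$ at time $t$. Put $h_t=\frac1{4\beta}\log\log t$. As $t\to\infty$, uniformly in $z$,
\begin{align*}
m_t(z)&\ge m^*-o(1) &&\text{for } z\le(1-C/\beta)h_t\,,\\
m_t(z)&\le -m^*+o(1) &&\text{for } z\ge(1+C/\beta)h_t\,.
\end{align*}
\end{theorem}

\begin{remark}
The inverse spectral gap agrees with $\tmix$ up to polynomial factors in $n$ (see~\cite{LP}), so it is also $e^{\Theta(n)}$. We do not identify the constant in the exponent. We expect that $n^{-1}\log\tmix$ has no limit, since the barrier depends on the position of $n$ relative to the scales $R_k$.
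\end{remark}

\subsection{Related work}
Fr\"ohlich and Pfister~\cite{FP} proved by correlation inequalities that a plus floor unbinds the Ising interface. Quantitative results came first for the solid-on-solid (SOS) model, a height function without overhangs or bubbles. Its repulsion was discovered in~\cite{BEF}, and its height and shape were determined in~\cite{CLMST14,CLMST16}. Gheissari and Lubetzky~\cite{GL} located the onset of repulsion for the Ising interface conditioned to stay in a half-space. For the hard floor, Chen, Gheissari and Lubetzky~\cite{CGL} determined the equilibrium height up to a factor $1+O(1/\beta)$.

The closest earlier work on the dynamics is that of Caputo, Lubetzky, Martinelli, Sly and Toninelli~\cite{CLMST14}. They proved that the SOS surface above a floor mixes in time $e^{\Theta(n)}$, and described its ascent through metastable heights. Theorems~\ref{thm:main} and~\ref{thm:cascade} are the Ising counterparts of their results. The SOS dynamics with a floor and an external field was studied in~\cite{CM,GLcascade}.

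For the low temperature 3D Ising model, the mixing time depends strongly on the boundary conditions. It is $e^{\Theta(n^2)}$ for free ones~\cite{Thomas}, and $e^{O(n^2)}$ for all of them~\cite{Mar}. For plus boundary conditions a bound $\exp(n^{1+o(1)})$ is proved in~\cite{Sug}; in two dimensions a polynomial bound was recently obtained in~\cite{GG}. For the floor, we know of no earlier superpolynomial lower bound, and of no upper bound beyond the general one. Continuum theories, which ignore the pinning of the interface by the lattice, predict that a wetting layer grows like $\log t$~\cite{Lip}. Theorem~\ref{thm:growth} shows that at low temperature the growth is far slower.

\subsection{Proof ideas}
Two features of the SOS model drive the analysis in~\cite{CLMST14}. The repulsion at height $k$ is produced by explicit spikes, and conditioning on a level line decouples its two sides. Neither is available here. The Ising interface also feels the floor through the bubbles of the plus phase, and these interactions have no definite sign. Estimating them term by term gives the repulsion at height $k$ only up to a factor $e^{O(k)}$, which at the relevant heights is a power of $n$. Theorem~\ref{thm:main} requires precision up to a constant factor.

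\subsubsection{The lower bound}
We never compute the repulsion. Pirogov--Sinai theory, in the form of~\cite{Zah,HKZ}, assigns a free energy to each layer, and we define $R_k$ through the differences of these free energies. Below scale $R_k$, layer $k$ is stable. This yields a restricted ensemble, as in~\cite{SS,CLMST14}, which traps the dynamics for time $e^{cR_k}$.

Two further facts are needed, and both come from correlation inequalities. The first is that $R_{k+1}=O(R_k)$, so that some $R_k$ is comparable to $n$. The second is that $\pi_n$ has escaped layer $k$ once $n\geq C\beta R_k$. To see this, we freeze the spins above height $k$ to minus along a grid of mesh $R_k$. Lifting the interface by one layer, as in~\cite{BEF,GL}, shows that this freezing is costly. It can only be costly if the wetting layer often reaches the frozen sites.

\subsubsection{The upper bound}
Canonical paths~\cite{JS} that sweep a plane through the cube cost $e^{O(n^2)}$. Even within the slab containing the interface they cost $e^{O(n\log n)}$. To remove the logarithm, we move between two independent samples by swapping their disagreement clusters (cf.~\cite{vdB,She}) one at a time. A completed swap preserves the weight of the pair, so we pay only for the cross-section of the cluster being swapped. If the two interfaces are mostly within one layer of each other, that cross-section is $O(n)$.

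Two typical interfaces might be further apart. We connect them by a chain of coarse height profiles that moves one layer at a time. The four functions theorem, applied after a vertical shift, shows that each profile in the chain has probability $e^{-o(n)}$. This is a version of the log-concavity of random surfaces proved by Sheffield~\cite{She}, and it requires no knowledge of the equilibrium height. The result is a weak Poincar\'e inequality~\cite{RW}. We apply it along two monotone sequences of measures, which lead to $\pi_n$ from the two extreme configurations. Weak Poincar\'e inequalities were combined with annealing in~\cite{HMRW}.

\subsection{Outline of paper}
Section~\ref{sec:prelim} collects the correlation inequalities and expansions that we use. Section~\ref{sec:scale} defines $R_k$ and studies the restricted ensemble. The two bounds of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}, and Theorems~\ref{thm:cascade} and~\ref{thm:growth} in Section~\ref{sec:growth}.

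\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write sites as $v=(x,z)$ with $x\in\Z^2$, and identify $v$ with the unit cube over $x$ between heights $z-1$ and $z$. Two cubes or faces \emph{touch} if they share a vertex, and $*$-connectivity refers to this relation. Otherwise, connectivity is nearest-neighbor. Distances are in $\ell^\infty$, intervals are integer intervals, $\N=\{1,2,\dots\}$ and $B_n=[1,n]^2$. The upward shift by one is $\theta$.

For $U\subset\Z^2$, let $\partial U$ be the set of points at distance one from $U$. The \emph{hull} of $U$ is its union with the finite components of its complement. We call $U$ \emph{simple} if it is finite and its complement is connected.

The Ising measure on $\Lambda$ with boundary condition $\eta$ is $\mu^\eta_\Lambda$, and sites outside $\Lambda$ are called \emph{frozen}. Let $\eta^j$ be the configuration that is plus exactly at heights $z\le j$. A superscript $j$ stands for $\eta^j$, so that $\pi_n=\mu^0_{\Lambda_n}$. Vertically infinite domains are understood as limits of finite ones.

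Constants $c,C$ are absolute, while $c_\beta,C_\beta$ may depend on $\beta$. We assume throughout that $\beta$ is large, and that $n$ is large given $\beta$. We freely use FKG monotonicity in the boundary conditions, and the monotone coupling of the dynamics.

\subsection{The cost of freezing spins}
For a configuration $\eta$ on $\Z^3$, let
\[ Z^\eta_\Lambda=\sum_{\sigma=\eta\text{ off }\Lambda}e^{-\beta(\cH(\sigma)-\cH(\eta))}\,,\qquad \Xi^\eta_\Lambda=Z^\eta_\Lambda/Z^+_\Lambda\,. \]
For $A\subset\Lambda$ we have
\begin{equation}\label{eq:freeze}
\frac{\Xi^\eta_\Lambda}{\Xi^\eta_{\Lambda\setminus A}}=\frac{\mu^+_\Lambda(\sigma_A\equiv+)}{\mu^\eta_\Lambda(\sigma_A=\eta_A)}\geq1\,.
\end{equation}
The inequality holds for one site by FKG and spin-flip symmetry, and in general by induction. Define
\[ \Delta^\eta_\Lambda(v)=\mu^+_\Lambda(\sigma_v=+)-\mu^\eta_\Lambda(\sigma_v=+)\,,\qquad D^\eta_\Lambda(A)=\log\frac{\mu^+_\Lambda(\sigma_A\equiv+)}{\mu^\eta_\Lambda(\sigma_A\equiv+)}\,,\qquad \chi=\tfrac12e^{-4\beta}\,. \]

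\begin{lemma}\label{lem:corr}
Let $A,A'\subset\Lambda$, and let $\eta$ be plus on $A\cup A'$.
\begin{enumerate}[(i)]
\item For adjacent $u,v\in\Lambda$ we have $\Delta^\eta_\Lambda(u)\geq\chi\Delta^\eta_\Lambda(v)$.
\item For $v\in\Lambda\setminus A'$ we have $\Delta^\eta_{\Lambda\setminus A'}(v)\le\Delta^\eta_\Lambda(v)$.
\item $D^\eta_\Lambda(A)$ is decreasing in $\eta$, and
$D^\eta_{\Lambda\setminus A'}(A\setminus A')\le D^\eta_\Lambda(A)\le C\beta\sum_{v\in A}\Delta^\eta_\Lambda(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A site with $i$ minus neighbors is minus with conditional probability $q_i=(1+e^{\beta(6-2i)})^{-1}$, and $q_{i+1}-q_i\geq\chi$. Under a monotone coupling, the two configurations differ at $v$ with probability $\Delta^\eta_\Lambda(v)$. This gives (i).

Lebowitz's inequality~\cite{Leb} states that an Ising ferromagnet with external fields $h$ or $h'$, where $h\geq|h'|$ pointwise, satisfies $\Cov_h(\sigma_u,\sigma_v)\le\Cov_{h'}(\sigma_u,\sigma_v)$. The fields induced by the boundary conditions $+$ and $\eta$ are of this kind, and remain so if the same nonnegative field is added to both. Hence adding such a field on $A'$ decreases $\Delta(v)$. Sending it to infinity gives (ii).

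The first claim in (iii) is FKG. Next, reveal the sites of $A$ one at a time. This writes $D^\eta_\Lambda(A)$ as a sum over $v\in A$ of the nonnegative terms
\begin{equation}\label{eq:term}
-\log\Big(1-\frac{\Delta^\eta_{\Lambda'}(v)}{\mu^+_{\Lambda'}(\sigma_v=+)}\Big)\,,
\end{equation}
where $\Lambda'$ is $\Lambda$ without the earlier sites. By (ii) and FKG, each term decreases when more sites are frozen to plus. Since $\mu^+_{\Lambda'}(\sigma_v=+)\geq\frac12$ and $\mu^\eta_{\Lambda'}(\sigma_v=+)\geq\frac12e^{-6\beta}$, each term lies between $\Delta^\eta_{\Lambda'}(v)$ and $C\beta\Delta^\eta_{\Lambda'}(v)$. Both inequalities follow.
\end{proof}

For finite $U\subset\Z^2$ and $j\geq0$, put $\Xi^j(U)=\Xi^j_{U\times\N}$ and $\Xi^\infty(U)=\Xi^0_{U\times\Z}$. Raising the boundary condition is equivalent to lowering the floor. So by~\eqref{eq:freeze}, $\Xi^j(U)$ increases to $\Xi^\infty(U)$ as $j\to\infty$, and
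\begin{equation}\label{eq:delta}
\delta_k(U):=\log\frac{\Xi^{k+1}(U)}{\Xi^k(U)}=D^{k+1}_{U\times\N}(U\times\{1\})\,.
\end{equation}
This is the gain from lifting the interface by one layer. We compare it with $N_k(U)=\sum_{x\in U}\Delta^k_{U\times\N}(x,1)$, which measures the contacts of the interface with the floor.

\begin{corollary}\label{cor:delta}
We have $\delta_{k+1}(U)\le\delta_k(U)$ and $\delta_k(B_n)\le4\beta n$, as well as
\begin{equation}\label{eq:sandwich}
\chi N_k(U)\le\delta_k(U)\le C\beta N_{k+1}(U)\,.
\end{equation}
More generally, for $1\le M\le\infty$,
\begin{equation}\label{eq:contact}
\chi\sum_{x\in U}\Delta^k_{U\times[1,M]}(x,1)\le\log\frac{\Xi^{k+1}_{U\times[1,M+1]}}{\Xi^k_{U\times[1,M]}}\,.
\end{equation}
\end{corollary}

\begin{proof}
The monotonicity and the upper bound in~\eqref{eq:sandwich} follow from Lemma~\ref{lem:corr}(iii). The boundary conditions $\eta^k,\eta^{k+1}$ differ on $4n$ boundary edges of $B_n\times\N$, so $\delta_k(B_n)\le 4\beta n$. The right side of~\eqref{eq:contact} equals $D^{k+1}_{U\times[1,M+1]}(U\times\{1\})$. By Lemma~\ref{lem:corr}(i),(ii), its term~\eqref{eq:term} at $(x,1)$ is at least $\chi\Delta^{k+1}_{U\times[2,M+1]}(x,2)$. Shifting down by one gives~\eqref{eq:contact}.
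\end{proof}

\subsection{The interface and the cluster expansion}
Consider $\mu^j_\Lambda$, where $\Lambda$ consists of one vertical interval, containing $j$ or $j+1$, over each point of a finite set $U$. The faces separating opposite spins form one infinite $*$-component, the \emph{interface} $\cI$, and finite ones, the \emph{bubbles}. A bubble $\gamma$ is the boundary of a finite set of sites $V(\gamma)$, so it has an even number of horizontal faces in each column. The single face in a column outside $U$ therefore belongs to $\cI$, and it follows that $V(\gamma)\subset\Lambda$.

Let $\sigma^\cI$ be the configuration obtained by erasing all bubbles, and let $\hgt_x$ be the height of the highest horizontal face of $\cI$ in column $x$. The \emph{excess area} $\fm(\cI)$ is the number of faces of $\cI$, not counting one horizontal face per column.

Given $\cI$, the sites of $\Lambda$ that do not touch $\cI$ follow the Ising measure with boundary condition $\sigma^\cI$. Hence any prescribed bubbles are all present with conditional probability at most $\prod e^{-\beta|\gamma|}$. Moreover,
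\begin{equation}\label{eq:phase}
\mu^j_\Lambda(\sigma_v=+\mid\cI)\le\mu^-_\Lambda(\sigma_v=+)\qquad\text{if }\sigma^\cI_v=-\,,
\end{equation}
and the same holds with the signs reversed.

A \emph{cluster} $X$ is a finite set of possible bubbles whose union is $*$-connected. Put $V(X)=\bigcup_{\gamma\in X}V(\gamma)$ and $\|X\|=\sum_{\gamma\in X}|\gamma|$. The cluster expansion~\cite{KP} writes the logarithm of the partition function of any finite family of possible bubbles as $\sum_X\Phi(X)$, summed over the clusters in that family. Here $\Phi$ is translation invariant, and the sum of $|\Phi(X)|e^{(\beta-C)\|X\|}$ over all $X$ containing a given vertex is at most one. This gives Dobrushin's representation~\cite{Dob}:
\begin{equation}\label{eq:dob}
\Xi^j_\Lambda=\sum_{\cI:\,\sigma^\cI=\eta^j\text{ off }\Lambda}\exp\Big(-\beta\fm(\cI)-\sum_{X\text{ touches }\cI,\ V(X)\subset\Lambda}\Phi(X)\Big)\,,
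\end{equation}
in which the summand is proportional to the probability of $\cI$. There are at most $C^{|U|+m}$ interfaces with excess area $m$, and for each of them the sum over $X$ is $O(|U|+m)$. Therefore
\begin{equation}\label{eq:crude}
\mu^j_\Lambda(\fm(\cI)\geq s)\le e^{-s}\,\mu^j_\Lambda(\fm(\cI)=0)\qquad\text{for } s\geq C|U|\,.
\end{equation}

\subsection{Contours and polymers}\label{sec:poly}
We recall the planar contour model of~\cite{HKZ}, with the conventions of~\cite[Ch.~7]{FV}. Writing $e^{-\Phi(X)}=1+(e^{-\Phi(X)}-1)$ turns~\eqref{eq:dob} into a sum over pairs $(\cI,\cX)$, where $\cX$ is a set of clusters touching $\cI$.

\begin{definition}
A point $x\in\Z^2$ is \emph{regular} for $(\cI,\cX)$ if, on the nine columns within distance one of $x$, the configuration $\sigma^\cI$ equals some $\eta^i$ and no $V(X)$ with $X\in\cX$ is present. A \emph{polymer} $\Gamma$ is a $*$-component $\supp\Gamma$ of the non-regular points, together with the part of $\sigma^\cI$ and the clusters over it. The polymers of $(\cI,\emptyset)$ are the \emph{contours} of $\cI$. Hulls and diameters refer to supports.
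\end{definition}

Contours are thickened versions of Dobrushin's walls, and each contour is part of exactly one polymer. In each component of $(\supp\Gamma)^c$, the points at distance one from the support are regular and form a $*$-connected set. They thus have a common height, the \emph{level} of that component. The level of the infinite component is the level of $\Gamma$. We denote the finite components by $U_i$ and their levels by $j_i$, and let $U_i^\circ$ be the set of points of $U_i$ at distance at least three from the support.

Extending $\Gamma$ flatly gives a pair whose only polymer is $\Gamma$. Let $\fm(\Gamma)$ be its excess area, and set
\[ \|\Gamma\|=\fm(\Gamma)+\sum_{X\in\Gamma}\|X\|\,,\qquad w(\Gamma)=e^{-\beta\fm(\Gamma)}\prod_{X\in\Gamma}(e^{-\Phi(X)}-1)\,. \]
The weight of $(\cI,\cX)$ is the product of $w(\Gamma)$ over its polymers. We have $\|\Gamma\|\geq4$ and $|\supp\Gamma|+\sum_i|\partial U_i^\circ|\le C\|\Gamma\|$. The interface of $\Gamma$ stays within $\|\Gamma\|/4$ of its level, since a layer containing a vertical face contains at least four. The faces of this interface over the support form a $*$-connected set of size $O(\|\Gamma\|)$, which every cluster of $\Gamma$ touches. Counting these sets and summing over the clusters gives, for polymers taken up to vertical shifts,
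\begin{equation}\label{eq:peierls}
\sum_{\Gamma:\,0\in\hull\Gamma}|w(\Gamma)|\,e^{(\beta-C)\|\Gamma\|}\le1\,.
\end{equation}

The weights may be negative. What makes the representation useful is the following exact identity.

\begin{lemma}\label{lem:decouple}
Prescribe some polymers, at given heights, and let $U'$ be the set of points of $U$ at distance at least three from their supports. The total weight of the remaining polymers is the ratio $Z^\eta/Z^+$ for the Ising model on $\Lambda\cap(U'\times\Z)$, with the boundary condition $\eta$ read off the prescribed polymers, times a positive factor that does not depend on $\Lambda$. In particular, a component $U_i\subset U$ containing no prescribed polymer contributes $\Xi^{j_i}(U_i^\circ)$ when $\Lambda=U\times\N$.
\end{lemma}

\begin{proof}
The only constraint on the rest of $(\cI,\cX)$ is that the points at distance one from the prescribed supports be regular. This fixes the columns at distance one and two to be flat, at the known levels, and free of clusters. Summing over $\cX$ undoes the expansion and gives the right side of~\eqref{eq:dob} for the stated domain and boundary condition. Formula~\eqref{eq:dob} applies there, since each prescribed polymer is attached to a frozen column with a single face, and so belongs to the interface.
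\end{proof}

A polymer \emph{lives in} $U$ if, outside $U$, its flat extension is flat at the level of the polymer and free of clusters. For weights $u$ on polymers up to vertical shifts, let $\cZ(U;u)$ be the sum of $\prod u(\Gamma)$ over families of polymers that live in $U$ and have supports at mutual distance at least two.

Let $U$ be simple. If $\Gamma$ is an outermost polymer, at level $j$, then each $U_i$ with $j_i\neq j$ is contained in $U$, and $U_i^\circ$ is simple. Apply Lemma~\ref{lem:decouple} to the outermost polymers, multiply and divide by $\Xi^j(U_i^\circ)$, and iterate. This gives
\begin{equation}\label{eq:gas}
\Xi^j(U)=\cZ(U;w_j)\,,\qquad w_j(\Gamma)=w(\Gamma)\varrho_j(\Gamma)\,,\qquad\varrho_j(\Gamma)=\prod_{i:\,j_i\neq j}\frac{\Xi^{j_i}(U_i^\circ)}{\Xi^j(U_i^\circ)}\,.
\end{equation}
Here $\Gamma$ is placed at level $j$, and we set $\varrho_j(\Gamma)=0$ if it then does not fit above the floor. Without a floor all these ratios equal one, and $\Xi^\infty(U)=\cZ(U;w)$.

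By~\eqref{eq:peierls}, the cluster expansion~\cite{KP} applies to any horizontally translation invariant weights with $|u(\Gamma)|\le e^{2\|\Gamma\|}|w(\Gamma)|$. It has the following standard consequences.
\begin{enumerate}[(E1)]
\item $\log\cZ(U;u)=f(u)|U|+r(U;u)$, where $|f(u)|\le e^{-\beta}$ and $|r(U;u)|\le e^{-\beta}|\partial U|$.
\item Forbidding any collection of polymers whose hulls come within distance one of a set $K$ changes $\log\cZ(U;u)$ by at most $e^{-\beta}|K|$.
\item If $u_j\to u$ pointwise, then $f(u_j)\to f(u)$ and $\sup_U|r(U;u_j)-r(U;u)|/|\partial U|\to0$.
\end{enumerate}
Property (E3) is dominated convergence in the expansion.

\subsection{The interface away from the floor}
The first estimate below is Dobrushin's~\cite{Dob}. We include its short proof because we need it for general $U$.

\begin{lemma}\label{lem:tail}
Let $U$ be simple and $k\geq1$. Under $\mu^j_{U\times\Z}$, the probability that $\cI$ has a horizontal face in a given column at distance at least $k$ from height $j$ is at most $e^{-(4\beta-C)k}$.
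\end{lemma}

\begin{proof}
The event is determined by the polymers whose hulls contain the column, and it forces $\sum\|\Gamma\|\geq4k$ for them. By (E2), each such family contributes at most $2\prod|w(\Gamma)|e^{\|\Gamma\|}$ in absolute value. Now sum using~\eqref{eq:peierls}.
\end{proof}

\begin{lemma}\label{lem:window}
Let $H=\lceil\log n\rceil$, let $U\subset B_n$ be simple, and let $U\times[j-H+1,j+H]\subset\Lambda\subset U\times\Z$. Then $\Xi^j_\Lambda\geq\frac12\Xi^\infty(U)$, and with $\mu^j_\Lambda$-probability at least $1-n^{-60}$ the interface stays within $H/2$ of height $j$. Furthermore,
\begin{equation}\label{eq:ceiling}
\Xi^0_{\Lambda_n}\geq\tfrac12\,\Xi^0(B_n)\,.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail} and~\eqref{eq:crude}, with $\mu^j_{U\times\Z}$-probability at least $1-n^{-70}$ the interface stays within $H/2$ of $j$ and has $\fm(\cI)\le Cn^2$. For such $\cI$, the exponents in~\eqref{eq:dob} for $\Lambda$ and for $U\times\Z$ differ by at most $Cn^2e^{-(\beta-C)H/2}\le n^{-70}$. These interfaces thus contribute at least $(1-n^{-60})\Xi^\infty(U)$ to $\Xi^j_\Lambda$. Since $\Xi^j_\Lambda\le\Xi^\infty(U)$ by~\eqref{eq:freeze}, the first two claims follow.

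For $0\le j\le n$, the ratio $\Xi^j_{\Lambda_n}/\Xi^j(B_n)$ is the $\mu^j_{B_n\times\N}$-probability that layer $n+1$ is all minus, divided by a quantity independent of $j$. It therefore decreases in $j$. For $j=\lfloor n/2\rfloor$ it is at least $\frac12$ by the first claim.
\end{proof}

\section{The critical scale of a layer}\label{sec:scale}

Let $\cR_R$ be the event that every contour has diameter at most $R$. For a square $B$, the \emph{restricted ensemble} at layer $k$ is
\[ \hat\mu^k_{B,R}=\mu^k_{B\times\N}(\,\cdot\mid\cR_R)\,. \]
The aim of this section is to find a scale below which layer $k$ is stable, and at which the gain from lifting is already comparable to the perimeter.

\begin{proposition}\label{prop:scale}
There is a non-decreasing sequence of integers $R_k\geq100$ with the following properties.
\begin{enumerate}[(i)]
\item For every square $B$, every $x\in B$, every $R\le R_k+2$ and every $r\geq1$, the measure $\hat\mu=\hat\mu^k_{B,R}$ satisfies $\hat\mu[(\hgt_x-k)^+]\le e^{-2\beta}$. Also, any given point lies in a contour of diameter at least $r$ with $\hat\mu$-probability at most $e^{-r}$.
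\item A square $Q$ of side $R_k$ has $\delta_k(Q)\geq R_k/4$.
\item For all large $k$ we have $e^{(4\beta-C)k}\le R_k\le e^{(4\beta+C)k}$ and $R_{k+1}\le C_\beta R_k$.
\end{enumerate}
\end{proposition}

Following~\cite{Zah}, we truncate the weights in~\eqref{eq:gas}. Let $\hat w_j(\Gamma)=w_j(\Gamma)\one\{\varrho_j(\Gamma)\le e^{2\|\Gamma\|}\}$ and $f_j=f(\hat w_j)$, and define
\[ b_k=\sup_{j\geq k}\,(f_{j+1}-f_j)\,,\qquad R_k=\lfloor1/b_k\rfloor\,. \]
Since $\varrho_j(\Gamma)\to1$ as $j\to\infty$, the sequence $f_j$ converges by (E3). Hence $0\le b_k\le2e^{-\beta}$ and $b_k\downarrow0$. For the moment we allow $R_k=\infty$.

\begin{lemma}\label{lem:stable}
If $j\geq k$ and all contours of $\Gamma$ have diameter at most $R_k+2$, then $\varrho_j(\Gamma)\le e^{2\|\Gamma\|}$.
\end{lemma}

\begin{proof}
We induct on the largest diameter $d$ of a contour of $\Gamma$, simultaneously for all $j\geq k$. Factors of $\varrho_j(\Gamma)$ with $j_i<j$ are at most one, because $\Xi^j$ increases in $j$.

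A component $U_i$ with $j_i\neq j$ lies in the hull of a single contour of $\Gamma$. So the polymers living in $U_i^\circ$ have contours of diameter less than $d$. By induction, the truncation has no effect on them at any level that is at least $k$. For $j_i>j$, \eqref{eq:gas} and (E1) then give
\[ \log\frac{\Xi^{j_i}(U_i^\circ)}{\Xi^j(U_i^\circ)}\le b_k(j_i-j)|U_i|+2e^{-\beta}|\partial U_i^\circ|\,. \]
The flat extension of $\Gamma$ differs from $\eta^j$ on at least $\sum_i|j_i-j||U_i|$ sites. Along each line parallel to the first axis, these differences form runs of length at most $d+1$, and each run ends in two vertical faces. Hence $\sum_i|j_i-j||U_i|\le(d+1)\|\Gamma\|/2$. Since $b_k(d+1)\le2$ and $\sum_i|\partial U_i^\circ|\le C\|\Gamma\|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
(i) In the recursion leading to~\eqref{eq:gas}, the restriction $\cR_R$ is void inside any $U_i$ with $j_i\neq k$, since such a component lies in the hull of a contour. So the restricted partition function is $\cZ(B;u)$, where $u(\Gamma)=w_k(\Gamma)$ if all contours of $\Gamma$ have diameter at most $R$, and $u(\Gamma)=0$ otherwise. By Lemma~\ref{lem:stable}, (E1)--(E2) apply to $u$.

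Let $g$ be either $(\hgt_x-k)^+$ or the indicator that $x$ lies in a contour of diameter at least $r$. Then $g=0$ unless $x$ is in the hull of a polymer. Decompose according to the outermost such polymer $\Gamma$. Either $g$ is determined by $\Gamma$, or it is determined by the interface over some $U_i^\circ\cap B$. In the second case, summing over the polymers there produces the mean of $g$ under a probability measure, namely the restricted ensemble of that region at level $j_i$. Call this value, or this mean, $\bar g(\Gamma)$. By (E2),
\[ \hat\mu[g]\le\sum_{\Gamma:\,x\in\hull\Gamma}|w(\Gamma)|\,e^{3\|\Gamma\|}\,\bar g(\Gamma)\,. \]
For the first choice of $g$, \eqref{eq:crude} gives $\bar g(\Gamma)\le\|\Gamma\|+C|\hull\Gamma|\le C\|\Gamma\|^2$. For the second, $\bar g(\Gamma)\le\one\{\|\Gamma\|\geq r/C\}$. Both bounds now follow from~\eqref{eq:peierls}.

We next show that $R_k$ is finite. Let $Q$ be a square of side $L\le R_k$. Then $\mu^k_{Q\times\N}=\hat\mu^k_{Q,L+1}$, so (i) and~\eqref{eq:phase} give $\Delta^k_{Q\times\N}(x,k+1)\geq\frac12$ for all $x\in Q$. By Lemma~\ref{lem:corr}(i) and Corollary~\ref{cor:delta},
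\[ \tfrac12\chi^{k+1}L^2\le\chi N_k(Q)\le\delta_k(Q)\le4\beta L\,. \]
Hence $R_k\le8\beta\chi^{-k-1}$, which is also the upper bound on $R_k$ in (iii).

(ii) Let $Q$ have side $R_k$. By Lemma~\ref{lem:stable}, (E1) and (E3), for every $j\geq k$,
\begin{equation}\label{eq:deltaexp}
\big|\delta_j(Q)-(f_{j+1}-f_j)R_k^2\big|\le\epsilon_jR_k\,,\qquad\text{where }\epsilon_j\le Ce^{-\beta}\text{ and }\epsilon_j\to0\,.
\end{equation}
Choose $j\geq k$ with $f_{j+1}-f_j\geq b_k/2$. Then $\delta_k(Q)\geq\delta_j(Q)\geq R_k/4$.

(iii) By Lemma~\ref{lem:corr}(ii), removing the floor increases $\Delta$. So by~\eqref{eq:phase} and Lemma~\ref{lem:tail}, we have $N_{k+1}(Q)\le R_k^2e^{-(4\beta-C)(k+1)}$. Together with (ii) and~\eqref{eq:sandwich}, this gives the lower bound on $R_k$. Finally, using both inequalities in~\eqref{eq:sandwich},
\[ \delta_{k+1}(Q)\geq\chi N_{k+1}(Q)\geq\frac{\chi}{C\beta}\,\delta_k(Q)\geq c_\beta R_k\,. \]
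On the other hand, \eqref{eq:deltaexp} gives $\delta_{k+1}(Q)\le b_{k+1}R_k^2+\epsilon_{k+1}R_k$. For large $k$ it follows that $b_{k+1}\geq c_\beta/(2R_k)$.
\end{proof}

\section{Bounding the mixing time from below}\label{sec:lower}

The lower bound follows from two estimates. The first says that the dynamics stays at layer $k$ for a long time. The second says that the equilibrium measure does not.

\begin{proposition}\label{prop:trap}
Let $k\le n$ and $100\le R\le\min(R_k,n)$. Run the dynamics for $\mu^0_{B_n\times[1,M]}$, for any finite $M$, started from all minus. For every increasing local function $g$ with values in $[0,1]$,
\[ \E g(\sigma_t)\le\hat\mu^k_{B_n,R}[g]+t\,n^8e^{-R/10}\,. \]
\end{proposition}

\begin{proposition}\label{prop:escape}
There is $C_0>0$ such that $\pi_n[V_k]\geq n^2/(C_0\beta)$ whenever $n\geq C_0\beta R_k$.
\end{proposition}

\subsection{Proof of the lower bound in Theorem~\ref{thm:main} modulo Propositions~\ref{prop:trap} and~\ref{prop:escape}}
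A path of plus spins cannot cross $\cI$. Hence $V_k\le\sum_{x\in B_n}(\hgt_x-k)^+$ under the restricted ensemble. Apply Proposition~\ref{prop:trap} to $g=V_k/n^3$ and use Proposition~\ref{prop:scale}(i). For $k\le n$ and $R_k\le n$, this gives
\begin{equation}\label{eq:trapV}
\E V_k(\sigma_t)\le e^{-2\beta}n^2+t\,n^{11}e^{-R_k/10}\,.
\end{equation}
Let $k$ be the largest integer with $C_0\beta R_k\le n$. By Proposition~\ref{prop:scale}(iii), $R_k\geq c_\beta n$ and $k=O(\log n)$. At time $t=e^{R_k/20}$, \eqref{eq:trapV} and Proposition~\ref{prop:escape} show that the law of $\sigma_t$ is at total variation distance at least $c/(\beta n)$ from $\pi_n$. This distance is also at most $2^{-\lfloor t/\tmix\rfloor}$ (see~\cite{LP}). Therefore $\tmix\geq t/(C\log n)$. \qed

\subsection{Proof of Proposition~\ref{prop:trap}}
Let $M'\geq M$ be finite, and put $\nu=\mu^k_{B_n\times[1,M']}$, $\cR=\cR_R$ and $\hat\nu=\nu(\cdot\mid\cR)$. By monotonicity, $\sigma_t$ is dominated by the dynamics for $\nu$ started from $\hat\nu$.

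The law of the latter at time $t$ is at most $\nu/\nu(\cR)$, so its restriction to $\cR$ is at most $\hat\nu$. By stationarity of $\nu$, the probability that it has left $\cR$ by time $t$ is at most $t\sum_v\hat\nu(\sigma^v\notin\cR)$, where $\sigma^v$ is $\sigma$ flipped at $v$. Hence
\[ \E g(\sigma_t)\le\hat\nu[g]+t\sum_v\hat\nu(\sigma^v\notin\cR)\,. \]
As $M'\to\infty$, the joint law under $\hat\nu$ of $\cI$ and of any finite set of spins converges to that under $\hat\mu^k_{B_n,R}$. It remains to bound the sum.

Flipping $v=(x,z)$ changes the interface only if $v$ touches it. For $z>n^3$, \eqref{eq:crude} shows that this has probability at most $e^{-z/2}$, uniformly in $M'$. Such sites contribute at most $e^{-n}$ in total.

Now let $z\le n^3$. The new interface is contained in the union of $\cI$, the faces of $v$, and the bubbles touching $v$. So every newly non-regular point lies within distance two of the projection of $v$ or of these bubbles. Suppose that these bubbles, and all contours within distance $R$ of $x$, have diameter less than $R/10$. Then any enlarged contour has diameter at most $2R/5+10\le R$, and $\sigma^v\in\cR$. By Proposition~\ref{prop:scale}(i) and the Peierls bound for bubbles, it follows that $\hat\nu(\sigma^v\notin\cR)\le CR^2e^{-R/10}$ for large $M'$. Summing over the $n^5$ sites with $z\le n^3$ completes the proof. \qed

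\subsection{Proof of Proposition~\ref{prop:escape}}
Write $R=R_k$, $B=B_n$ and $\Omega=B\times\N$. For $0\le a\le R$, let $G$ be the set of $x\in B$ with a coordinate equal to $a$ modulo $R+1$, and let $S=G\times[k+1,\infty)$. We bound from both sides the cost of freezing $S$ to minus,
\[ F=\log\big(\Xi^0_{\Lambda_n}/\Xi^0_{\Lambda_n\setminus S}\big)\,. \]

For the upper bound, freeze the sites of $S\cap\Lambda_n$ one at a time. As in~\eqref{eq:term}, with the signs reversed, a site $v$ contributes at most $C\beta[\mu^0_{\Lambda'}(\sigma_v=+)-\mu^-_{\Lambda'}(\sigma_v=+)]$, where $\Lambda'$ is the current domain. Given $\cP$, the remaining sites have minus boundary conditions. So the bracket is at most $\mu^0_{\Lambda'}(v\in\cP)$, which is at most $\pi_n(v\in\cP)$ by FKG. Thus
\begin{equation}\label{eq:Fupper}
F\le C\beta\sum_{v\in S}\pi_n(v\in\cP)\,.
\end{equation}

For the lower bound, we use~\eqref{eq:ceiling}, the bound $\delta_0(B)\le4\beta n$, and~\eqref{eq:freeze}:
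\[ \Xi^0_{\Lambda_n}\geq\tfrac12e^{-4\beta n}\,\Xi^1_\Omega\geq\tfrac12e^{-4\beta n}\,\Xi^1_{\Omega\setminus\theta S}\,,\qquad\Xi^0_{\Lambda_n\setminus S}\le\Xi^0_{\Omega\setminus S}\,. \]
The shift of $\Omega\setminus S$ is $\Omega\setminus\theta S$ with its first layer frozen. Hence
\[ F\geq D^1_{\Omega\setminus\theta S}(B\times\{1\})-4\beta n-1\,. \]
By Lemma~\ref{lem:corr}(iii), the first term decreases if we raise the boundary condition to $\eta^{k+1}$, which is still minus on $\theta S$. It decreases again if we then freeze $G\times[1,k+1]$ to plus. The system has now split into independent cylinders, one over each component $Q$ of $B\setminus G$, and by~\eqref{eq:delta} each contributes $\delta_k(Q)\geq0$. At least $n^2/(4R^2)$ of the components are squares of side $R$. By Proposition~\ref{prop:scale}(ii),
\[ F\geq\frac{n^2}{16R}-4\beta n-1\geq\frac{n^2}{32R}\,, \]
provided that $n/(\beta R)$ exceeds a large absolute constant.

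Combine this with~\eqref{eq:Fupper} and sum over the $R+1$ values of $a$. Each site above height $k$ belongs to $S$ for at most two of them, so $2C\beta\,\pi_n[V_k]\geq n^2/32$. \qed

\section{Bounding the mixing time from above}\label{sec:upper}

In this section we prove the following form of the upper bound.

\begin{theorem}\label{thm:upper}
For $t\geq e^{C\beta n}$ and every initial state, the law of $\sigma_t$ is within $n^{-10}$ of $\pi_n$ in total variation.
\end{theorem}

Put $H=\lceil\log n\rceil$ and $h=2H+1$. We define two sequences of Ising measures. Both start with all of $\Lambda_n$ frozen, release one site at each step, and end with $\pi_n$.
\begin{itemize}
\item In the \emph{lower} sequence, the sites are initially frozen to minus. They are released column by column in lexicographic order, each column from bottom to top.
\item In the \emph{upper} sequence, the sites are initially frozen to plus. First the top $h$ layers are released column by column in lexicographic order, each column from top to bottom. Then the other layers are released one after another, from top to bottom.
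\end{itemize}

\begin{proposition}\label{prop:poincare}
Let $\pi$ be a measure in either sequence, and let $\cE$ be the Dirichlet form of its Glauber dynamics. For every $g$ with values in $[0,1]$,
\[ \Var_\pi(g)\le e^{C\beta n}\cE(g,g)+n^{-40}\,. \]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:upper} modulo Proposition~\ref{prop:poincare}}
Let $\pi',\pi$ be consecutive measures in one of the sequences, and let $P_t$ be the semigroup of the dynamics for $\pi$. For $g$ with values in $[0,1]$, the function $y(t)=\Var_\pi(P_tg)$ satisfies $y'\le-2e^{-C\beta n}(y-n^{-40})$. So $y(T)\le2n^{-40}$ for $T=ne^{C\beta n}$. Since $\pi'$ is $\pi$ conditioned on one spin, $d\pi'/d\pi\le C_\beta$. By Cauchy--Schwarz, $\pi'P_T$ is within $C_\beta n^{-20}$ of $\pi$ in total variation.

Now run the dynamics of each measure of the sequence in turn, each for time $T$. At any time $t\geq n^3T$, the resulting chain is within $C_\beta n^{-17}$ of $\pi_n$. Under the monotone coupling, the true dynamics from any initial state lies between the chains of the lower and upper sequences. These two chains differ at a given site with probability at most $C_\beta n^{-17}$. A union bound over the sites concludes the proof. \qed

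\subsection{Coarse profiles}
Fix a measure $\pi$ from one of the sequences, let $\Lambda$ be its set of released sites, and regard its configurations as defined on all of $\Z^3$. After a vertical translation, the following properties hold.
\begin{enumerate}[(S1)]
\item In each column, the frozen plus sites lie below $\Lambda$ and the frozen minus sites, which in turn lie above $\Lambda$.
\item There is a lexicographic initial segment $U$ of $B_n$ such that $U\times[2,h]\subset\Lambda\subset\{z\geq1\}$, and $\Lambda$ meets at most one column outside $U$.
\item All frozen plus sites have height at most $h$. They have height at most $1$ unless $\Lambda\subset\{z\le h\}$.
\end{enumerate}

Tile $\Z^2$ by squares of side $\ell=\lfloor n^{0.9}\rfloor$, and call those contained in $U$ \emph{blocks}. The blocks cover all but $O(n\ell)$ points of $U$. A \emph{profile} $\kappa$ assigns a height $\kappa_Q\in[0,h]$ to each block $Q$. There are at most $\exp(n^{0.21})$ profiles.

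\begin{definition}
A configuration $\sigma$ is \emph{low} if every connected set of more than $n$ plus sites of $\Lambda$ lies in $\{z\le h\}$. A block $Q$ is \emph{good} for $(\sigma,\kappa)$ if the set of $v\in Q\times[1,h]$ with $\sigma_v\neq\eta^{\kappa_Q}_v$ contains
\begin{enumerate}[(a)]
\item at most $|Q|/10$ sites in each layer, and
\item at most $|Q|$ sites whose monochromatic component in $U\times[1,h]$ has more than $n$ sites.
\end{enumerate}
Let $\cA(\kappa,m)$ be the set of low $\sigma$ for which all but at most $m$ blocks are good for $(\sigma,\kappa)$. Put $m_0=n^{0.12}$.
\end{definition}

Proposition~\ref{prop:poincare} rests on three lemmas. The first says that typical configurations have a profile. The second finds likely profiles between any two likely ones. The third bounds the cost of moving between neighboring profiles.

\begin{lemma}\label{lem:regular}
Under $\pi$, the configuration is low with probability at least $1-n^{-50}$. With probability at least $1-e^{-n}$, there is a profile for which all but at most $m_0$ blocks are good.
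\end{lemma}

\begin{lemma}\label{lem:interpolate}
For profiles $\kappa,\kappa'$ and $0\le i\le h$, the profile $\kappa^i=\min(\kappa+i,\kappa')$ satisfies
\[ \pi(\cA(\kappa^i,3m_0))\geq\pi(\cA(\kappa,m_0))\,\pi(\cA(\kappa',m_0))-e^{-n}\,. \]
\end{lemma}

\begin{lemma}\label{lem:transport}
If $|\kappa_Q-\kappa'_Q|\le1$ for every block $Q$, then for every $g$,
\[ \sum_{\sigma\in\cA(\kappa,3m_0)}\ \sum_{\sigma'\in\cA(\kappa',3m_0)}\pi(\sigma)\pi(\sigma')\big(g(\sigma)-g(\sigma')\big)^2\le e^{C\beta n}\cE(g,g)\,. \]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
Call $\kappa$ \emph{heavy} if $\pi(\cA(\kappa,m_0))\geq\exp(-n^{0.3})$. By Lemma~\ref{lem:regular} and the count of profiles, the sets $\cA(\kappa,m_0)$ with $\kappa$ heavy cover all but $n^{-40}$ of the mass of $\pi$.

Let $\kappa,\kappa'$ be heavy. The profiles $\kappa^h,\dots,\kappa^0$ lead from $\kappa'$ to $\min(\kappa,\kappa')$, and the symmetric construction continues to $\kappa$. Along this chain, consecutive profiles differ by at most one on each block. By Lemma~\ref{lem:interpolate}, each of the sets $\cA(\cdot,3m_0)$ in the chain has mass at least $\exp(-3n^{0.3})$.

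Take independent samples from $\pi$ conditioned on these sets, using $\cA(\kappa',m_0)$ and $\cA(\kappa,m_0)$ at the two ends. Apply Lemma~\ref{lem:transport} to each of the $2h$ consecutive pairs. By Cauchy--Schwarz, the two end samples $\sigma',\sigma$ satisfy $\E(g(\sigma)-g(\sigma'))^2\le e^{C\beta n}\cE(g,g)$, for a larger $C$. Finally, write $\Var_\pi(g)=\frac12\sum\pi(\sigma)\pi(\sigma')(g(\sigma)-g(\sigma'))^2$ and sum over the pairs of heavy profiles.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:interpolate}}
Let $A=\cA(\kappa,m_0)$ and $A'=\cA(\kappa',m_0)$. For $\sigma\in A$ and $\sigma'\in A'$, put
\[ \tau=(\theta^i\sigma)\wedge\sigma'\,,\qquad\tau'=\sigma\vee(\theta^{-i}\sigma')\,, \]
and let $T,T'$ be the sets of all $\tau,\tau'$ so obtained. By (S1), both $\tau$ and $\tau'$ take the correct values on the frozen sites.

Let $\cH$ count only the edges that meet a column of $B_n$. It is then finite, submodular, and invariant under vertical shifts. The four functions theorem~\cite{AD} states that a log-supermodular weight $W$ on a finite distributive lattice satisfies $W(E)W(E')\le W(E\wedge E')W(E\vee E')$ for all subsets $E,E'$. Apply it to $W=e^{-\beta\cH}$, $E=\theta^iA$ and $E'=A'$. Since $E\wedge E'=T$ and $E\vee E'=\theta^iT'$, we obtain
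\[ \pi(A)\pi(A')\le\pi(T)\pi(T')\le\pi(T)\,. \]

Every $\tau\in T$ is low, because $\tau\le\sigma'$. Let $Q$ be good for both $(\sigma,\kappa)$ and $(\sigma',\kappa')$. By (a), the density of plus spins of $\tau$ over $Q$ is at least $0.8$ in each layer $z\in[1,\kappa^i_Q]$, and at most $0.1$ in each layer $z\in[\kappa^i_Q+1,h]$. Here we used that the sites of $Q\times(-\infty,0]$ are plus. If $Q$ is also good for $(\tau,\tilde\kappa)$, then necessarily $\tilde\kappa_Q=\kappa^i_Q$. So every $\tau\in T$ that satisfies the second event of Lemma~\ref{lem:regular} belongs to $\cA(\kappa^i,3m_0)$. \qed

\subsection{Proof of Lemma~\ref{lem:transport}}
Let $\mathfrak F$ be the family consisting of $\Z^3$ and of the sets
\[ \{a\le x_1\le a+1\}\cup\{a'\le x_1\le a'+1\}\cup\{a\le x_1\le a',\ |x_2-b|\le1\}\,,\qquad a,a',b\in[-1,n+1]\,. \]
Call a connected set $K\subset\Lambda$ \emph{narrow} if its sites can be ordered so that the following holds. For each initial segment $I$ there is $\Sigma\in\mathfrak F$ such that $|K\cap\Sigma|\le40n$, and $\Sigma$ contains both endpoints of every edge between $I$ and $K\setminus I$. Fix such an order for each narrow set.

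\smallskip\noindent\emph{Step 1: disagreement clusters are narrow.}
Let $\sigma,\sigma'$ be as in the lemma, and let $K$ be a connected set on which $\sigma-\sigma'$ is constant and nonzero. If $|K|\le n$, take $\Sigma=\Z^3$. Otherwise $K$ lies in $\{1\le z\le h\}$, since it is plus in one of two low configurations.

Removing the one column outside $U$ splits $K$ into at most $4h$ pieces. The removed sites and the pieces of size at most $n$ have $O(hn)$ sites in total. Every other piece lies in a monochromatic component of more than $n$ sites, in both configurations. By (b), these pieces have at most $3|Q|$ sites over a block $Q$ that is good for both configurations: at most $|Q|$ for each configuration, and at most $|Q|$ in the layer where $\eta^{\kappa_Q}$ and $\eta^{\kappa'_Q}$ differ. The remaining columns carry $O(hm_0\ell^2+hn\ell)=o(n^2/h)$ sites.

Put $s=\lfloor n/h\rfloor$. It follows that any $s$ consecutive planes $\{x_1=a\}$ contain at most $5sn$ sites of $K$. So among them there are two adjacent planes containing at most $11n$. We can thus choose $-1=a_0<a_1<\dots<a_p=n+1$, with gaps at most $3s$, such that each set $\{a_q\le x_1\le a_q+1\}$ contains at most $11n$ sites of $K$. Order $K$ by the strips $\{a_q<x_1\le a_{q+1}\}$, and within each strip by $x_2$. For an initial segment ending in strip $q$ and row $b$, take $\Sigma$ with $a=a_q$ and $a'=a_{q+1}$. Then $|K\cap\Sigma|\le22n+3(3s+1)h\le40n$.

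\smallskip\noindent\emph{Step 2: swapping.}
Given any pair $(\sigma,\sigma')$, declare each edge along which $\sigma-\sigma'$ is constant and nonzero to be open, independently with probability $p_0=1-e^{-2\beta}$. Call the set of open edges $\omega$, and let $\mathbf Q(\sigma,\sigma',\omega)$ be the joint law when $(\sigma,\sigma')\sim\pi\otimes\pi$.

Condition on the set $\{\sigma\neq\sigma'\}$ and on the spins off it. Then $(\sigma-\sigma')/2$ is an Ising model on this set, with free boundary conditions and cost $2\beta$ per disagreement, and $\omega$ is its Edwards--Sokal bond configuration. Consequently, $\mathbf Q$ is invariant under exchanging $\sigma$ and $\sigma'$ on any union of open clusters. Also, closing an open edge multiplies $\mathbf Q$ by $(1-p_0)/p_0\geq e^{-2\beta}$.

For a pair as in the lemma, all open clusters are narrow by Step 1. Transform $\sigma$ into $\sigma'$ by flipping the sites of $\{\sigma\neq\sigma'\}$ one at a time. Take the open clusters in the order of their lexicographically first sites, and each cluster in its fixed order. Consider the step that flips a site $v$ in a cluster $K$, after an initial segment $I$ of $K$, with associated set $\Sigma$. Let $(\zeta,\zeta')$ be the pair obtained by exchanging $\sigma$ and $\sigma'$ on all the sites already flipped. Let $\omega'$ be $\omega$ with the edges between $I$ and $K\setminus I$ closed. At most $240n$ edges were closed, and the exchanged set is a union of clusters of $\omega'$. Hence
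\[ \mathbf Q(\sigma,\sigma',\omega)\le e^{480\beta n}\,\mathbf Q(\zeta,\zeta',\omega')\,. \]

We claim that $(\sigma,\sigma',\omega)$ is determined by $(\zeta,\zeta',\omega',v)$, the set $\Sigma$, and at most $240n$ further bits. Explore $K$ from $v$ by breadth-first search in $\omega$. At a site outside $\Sigma$, the incident edges have the same state in $\omega$ and $\omega'$. At each of the at most $40n$ sites of $K\cap\Sigma$, use six bits to record their states in $\omega$. This recovers $K$ and $\omega$. Since $\{\zeta\neq\zeta'\}=\{\sigma\neq\sigma'\}$, it also recovers the order of the flips, hence the exchanged set, hence $(\sigma,\sigma')$.

Each path has at most $n^3$ steps. By Cauchy--Schwarz, the sum in the lemma is at most
\[ n^3\,|\mathfrak F|\,2^{240n}e^{480\beta n}\sum_v\sum_{\zeta,\zeta',\omega'}\mathbf Q(\zeta,\zeta',\omega')\big(g(\zeta^v)-g(\zeta)\big)^2\,. \]
The first marginal of $\mathbf Q$ is $\pi$, and all flip rates are at least $\frac12e^{-6\beta}$. So this is at most $e^{C\beta n}\cE(g,g)$. \qed

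\subsection{Proof of Lemma~\ref{lem:regular}}
Put $j=H+1$. We begin with the first claim, which is trivial if $\Lambda\subset\{z\le h\}$. Otherwise, (S3) shows that $\pi$ is dominated by $\mu^j_{B_n\times[2,\infty)}$. By Lemma~\ref{lem:window}, with probability at least $1-n^{-60}$, every plus cluster adjacent to a frozen plus site lies in $\{z\le h\}$. Any other plus cluster is surrounded by minus spins. By the Peierls argument, the probability that one of these has more than $n$ sites is at most $\exp(-n^{2/3})$.

For the second claim we compare with the model without a floor, as is done for the conditioned interface in~\cite[\S4]{GL}. Let $\Lambda_0=\Lambda\cap(U\times\Z)$ and $\mu=\mu^j_{\Lambda_0}$. Given the spins in the extra column, the boundary condition that $\pi$ imposes on $\Lambda_0$ differs from $\eta^j$ on $O(nh)$ edges. The event in question depends only on the spins in $U\times[1,h]$. So it suffices to show that it fails with $\mu$-probability at most $\exp(-cn^{1.01})$.

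\smallskip\noindent\emph{Step 1: exponential moments of contours.}
Let $\lambda(W)\geq0$ be a function of contours that is invariant under vertical shifts and satisfies $\lambda(W)\le\|W\|$. Let $\lambda(\Gamma)$ be its sum over the contours of $\Gamma$. We claim that
\begin{equation}\label{eq:moment}
\mu\Big[\exp\sum_W\lambda(W)\Big]\le2\exp\Big(\sum_{\Gamma\text{ lives in }U}|w(\Gamma)|\,e^{\|\Gamma\|}\big(e^{\lambda(\Gamma)}-1\big)\Big)\,.
\end{equation}
To see this, write $e^{\lambda(\Gamma)}=1+(e^{\lambda(\Gamma)}-1)$ for each polymer, and call the polymers that receive the second term \emph{marked}. Fix the marked polymers and their heights. By Lemma~\ref{lem:decouple}, the unmarked ones sum to a positive multiple of a ratio $Z^\eta/Z^+$. By~\eqref{eq:freeze}, this ratio only increases when $\Lambda_0$ is replaced by $U\times\Z$.

After this replacement, sum over the heights of the marked polymers. The result is at most $\cZ(U;w)$ with all polymers within distance one of the marked supports forbidden. By (E2), this is at most $\Xi^\infty(U)\prod e^{\|\Gamma\|}$, the product being over the marked polymers. Bound their weights in absolute value, sum over them, and divide by $\Xi^j_{\Lambda_0}\geq\frac12\Xi^\infty(U)$. This gives~\eqref{eq:moment}.

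\smallskip\noindent\emph{Step 2: the interface is flat on most blocks.}
Call a contour \emph{large} if $\|W\|\geq H$, and \emph{small} otherwise. Let $\mathcal L$ be the union of the supports of the large contours. For $\lambda(W)=\|W\|\one\{W\text{ is large}\}$, the right side of~\eqref{eq:moment} is at most $4$, by~\eqref{eq:peierls}. Hence $|\mathcal L|\le Cn^{1.01}$, except with probability $4\exp(-n^{1.01})$.

Next fix a block $Q$, and let $Y_Q=\sum\|W\|\,|\hull W|$, summed over the small contours whose hulls meet $Q$. Since $|\hull W|\le C_1\|W\|^2$, we may take $\lambda(W)=\|W\|\,|\hull W|/(C_1H^2)$ for these contours, and $\lambda=0$ for all others. Then $\lambda(\Gamma)\le\min(\|\Gamma\|,\|\Gamma\|^3/H^2)$, so the sum in~\eqref{eq:moment} is at most $e^{-\beta}|Q|/H^2$. Hence $Y_Q\le|Q|/50$, except with probability $\exp(-n^{1.5})$.

Assume that these bounds hold for $\mathcal L$ and for every block. Then all but $m_0$ blocks contain at most $\ell/h$ points of $\mathcal L$. In such a block $Q$, the rows and columns of $Q$ that avoid $\mathcal L$ form a connected set $Q'$, with $|Q\setminus Q'|\le\ell^2/h^2$.

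For $x\notin\mathcal L$, let $\phi(x)$ be $j$ plus the sum of the level changes across the large contours that surround $x$. This function is constant on $Q'$. In column $x$, the configuration $\sigma^\cI$ differs from $\eta^{\phi(x)}$ on at most $\sum\|W\|$ sites, summed over the small contours whose hulls contain $x$. Let $\kappa_Q$ be the point of $[0,h]$ nearest to the value of $\phi$ on $Q'$. Then
\begin{equation}\label{eq:flat}
\big|\{v\in Q\times[1,h]:\sigma^\cI_v\neq\eta^{\kappa_Q}_v\}\big|\le Y_Q+\ell^2/h\le|Q|/20\,.
\end{equation}

\smallskip\noindent\emph{Step 3: bubbles.}
If $\sigma_v\neq\sigma_v^\cI$, then $v\in V(\gamma)$ for some bubble $\gamma$, and so is the whole monochromatic component of $v$. The set $V(\gamma)$ meets at most $|\gamma|/2$ columns.

For a block $Q$ and $z\in[1,h]$, let $Y_{Q,z}$ be the total number of faces of the bubbles with $V(\gamma)\cap(Q\times\{z\})\neq\emptyset$. Let $Y$ be the total number of faces of the bubbles with $|V(\gamma)|>n$ that meet $U\times[1,h]$. The Peierls bound gives $\mu[e^{Y_{Q,z}}]\le\exp(e^{-\beta}|Q|)$ and $\mu[e^Y]\le2$. So except with probability $3\exp(-n^{1.01})$, we have $Y\le n^{1.01}$, and $Y_{Q,z}\le|Q|/20$ for all $Q,z$.

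On this event, consider a block satisfying~\eqref{eq:flat}. The count in (a) is at most $|Q|/20+|Q|/40$, and the count in (b) is at most $|Q|/20+hn^{1.01}$. The block is therefore good. \qed

\section{The growth of the wetting layer}\label{sec:growth}

\subsection{Proof of Theorem~\ref{thm:cascade}}
The bounds on $R_k$ are in Proposition~\ref{prop:scale}(iii), and~\eqref{eq:early} follows from~\eqref{eq:trapV} with $c=1/500$.

For~\eqref{eq:late}, let $L=\lceil C_0\beta R_k\rceil$. Place at least $n^2/(9L^2)$ mutually non-adjacent cubes of side $L$ on the floor of $\Lambda_n$, and freeze all other sites to minus. This lowers the dynamics and makes the cubes independent. By Theorem~\ref{thm:upper}, at any time $t\geq e^{C\beta L}$ each cube is within $L^{-10}$ of $\pi_L$. By Proposition~\ref{prop:escape}, each then contributes at least $L^2/(2C_0\beta)$ to $\E V_k(\sigma_t)$. The total is at least $n^2/(18C_0\beta)\geq\beta^{-2}n^2$. \qed

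\subsection{Proof of Theorem~\ref{thm:growth}}
For the first bound, let $n=\lfloor(\log t)/(C\beta)\rfloor$, with $C$ as in Theorem~\ref{thm:upper}. The half-space dynamics is invariant under horizontal translations, and it dominates the dynamics in $\Lambda_n$. Since $\mu^+_{\Lambda_n}[\sigma_v]\geq m^*$ for every $v$, we get for $z\le n$ that
\[ m_t(z)\geq m^*-\frac2{n^2}\sum_{x\in B_n}\Delta^0_{\Lambda_n}(x,z)-2n^{-10}\,. \]
By~\eqref{eq:contact}, \eqref{eq:freeze} and~\eqref{eq:ceiling},
\[ \chi\sum_{x\in B_n}\Delta^0_{\Lambda_n}(x,1)\le\log\frac{2\,\Xi^1(B_n)}{\Xi^0(B_n)}\le4\beta n+1\,. \]
Lemma~\ref{lem:corr}(i) now gives $m_t(z)\geq m^*-5\beta\chi^{-z}\cdot 2/n-2n^{-10}$. As $\chi^{-1}=2e^{4\beta}$ and $\log n=\log\log t+O_\beta(1)$, this is $m^*-o(1)$ for $z\le(1-C/\beta)h_t$.

For the second bound, let $n=\lceil t^2\rceil$ and $R=\lceil300\log t\rceil$, and let $k$ be minimal with $R_k\geq R$. By Proposition~\ref{prop:scale}(iii), $k\le(1+C/\beta)h_t$. Let $v=(x,z)$, with $x$ at the center of $B_n$ and $z>k$. By finite speed of propagation, $\sigma_t(v)$ agrees with probability $1-o(1)$ with the spin at $v$ in the dynamics on $B_n\times[1,z+n]$. Apply Proposition~\ref{prop:trap} to $g=\one\{\sigma_v=+\}$, noting that $tn^8e^{-R/10}\to0$. By~\eqref{eq:phase} and Proposition~\ref{prop:scale}(i),
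\[ m_t(z)\le-m^*+2\hat\mu^k_{B_n,R}(\hgt_x\geq z)+o(1)\le-m^*+\frac2{z-k}+o(1)\,. \]
For $z\geq(1+2C/\beta)h_t$ we have $z-k\to\infty$, which completes the proof. \qed

\end{document}
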